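\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defin}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\te}{\theta}
\newcommand{\R}{{\mathbb R}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\esssup}{\operatorname*{ess\,sup}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}

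\begin{document}

\title[Boundary regularity via the normal velocity]{Regularity at a no-slip boundary via the normal velocity for the Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that regularity of a suitable weak solution of the three dimensional Navier-Stokes equations at a smooth no-slip boundary is governed by one scalar, the velocity component normal to the boundary. Firstly, if a scale invariant norm of this component is below a threshold independent of the solution, then there are no boundary singularities. This gives the critical one-component Serrin criterion for all $3<p<\infty$, the endpoint $L^\infty_tL^{3,\infty}_x$ with small norm, and a critical criterion in one entry of the velocity gradient. Secondly, if the norm is finite but arbitrarily large, then the scaled energy of the whole velocity is bounded and there are finitely many boundary singular points. Finally, if the pressure is bounded below, a boundary singularity can form only where the pressure on the wall concentrates to a point force.

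\medskip
\noindent 2020 {\em Mathematics Subject Classification.} primary 35Q30, secondary 35B65, 76D03.

\noindent {\it Keywords and phrases: Navier-Stokes equations, boundary regularity, one-component criteria, type I bound, pressure}
\end{abstract}

\maketitle

\section{Introduction}

Let $\Om\subset\R^3$ be a bounded domain with $C^\infty$ boundary, let $x_0\in\pa\Om$, and write $Q_r(x)=(\Om\cap B_r(x))\times(-r^2,0)$. We study suitable weak solutions of
\begin{equation}\label{nse}
u_t-\De u+\dv(u\otimes u)+\na\pi=0,\qquad \dv u=0\qquad\mbox{in }Q_{R_0}(x_0),
\end{equation}
which adhere to the wall,
\begin{equation}\label{noslip}
u=0\qquad\mbox{on }(\pa\Om\cap B_{R_0}(x_0))\times(-R_0^2,0).
\end{equation}
Here $0<R_0\le r_0$, where $r_0=r_0(\Om)$ is a small radius fixed in Section \ref{prelim}. The problem is local, so it includes the flat boundary of a half-space. A point $(x,0)$ is \emph{regular} if $u$ is bounded in some $Q_r(x)$, and \emph{singular} otherwise.

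Local theory at the wall is harder than in the interior because the pressure acts at a distance. Kang \cite{Kang05} and Seregin and \v Sver\'ak \cite{SS10} found bounded flows whose gradients are unbounded at the wall. Chang and Kang \cite{CK} showed that the gradient of a bounded solution can fail to lie in any prescribed $L^p$, $p>1$, and that smoothing at the wall is limited by the time integrability of the pressure (see also \cite{CK2}). Regularity criteria at the wall are nevertheless known, see \cite{Ser02,SSS,Kang04,GKT,Li} and the survey \cite{SSh}. These criteria restrict all three components of the velocity.

Away from boundaries, a much studied question, going back to Neustupa and Penel \cite{NP}, is whether one component suffices. Its natural form is the critical Serrin condition
\begin{equation}\label{serrin}
u_3\in L^q_tL^p_x,\qquad \frac3p+\frac2q=1 .
\end{equation}
In $\R^3$, Chemin and Zhang \cite{CZ} obtained critical criteria in Sobolev spaces, Chae and Wolf \cite{CW} treated $3/p+2/q<1$, and Wang, Wu and Zhang \cite{WWZ} reached the critical line with the smaller Lorentz space $L^{q,1}$ in time. Interior local results are in \cite{KN,KRZ}. In \cite{KRZ} the required smallness of $u_3$ depends on the size of the solution. We know of no scale invariant one-component criterion at a no-slip boundary.

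Our first purpose is to settle \eqref{serrin} at the wall, for the normal component and $3<p<\infty$. Put
\[
d(x)=\operatorname{dist}(x,\pa\Om),\qquad \nu=\na d,\qquad u_\nu=u\cdot\nu,\qquad \Om_r=\{x\in\Om:d(x)<r\}.
\]
We call a pair $(p,q)$ \emph{admissible} if
\begin{equation}\label{adm}
\frac32<p<\infty,\qquad 2<q<\infty,\qquad \frac3p+\frac2q\le2,
\end{equation}
and \emph{strictly admissible} if the last inequality is strict. Let $X^p$ be the weak space $L^{p,\infty}$ in the strict case, and $L^p$ in the case of equality. Our hypotheses concern the scale invariant number
\begin{equation}\label{defN}
\calN=\limsup_{r\to0}\ r^{1-\frac3p-\frac2q}\,
\norm{u_\nu}_{L^q(-r^2,0;\,X^p(\Om_r\cap B_{R_0}(x_0)))} .
\end{equation}

\begin{theo}\label{thmA}
Let $(p,q)$ be admissible. There is $\ep=\ep(\Om,p,q)>0$ with the following property. If $(u,\pi)$ is a suitable weak solution of \eqref{nse}--\eqref{noslip} with $\calN\le\ep$, then $(x,0)$ is regular for every $x\in\pa\Om\cap B_{R_0}(x_0)$.
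\end{theo}

The threshold $\ep$ does not depend on $R_0$, on the tangential velocity or on the pressure.

\begin{coro}\label{corA}
The conclusion of Theorem \ref{thmA} holds under any one of the following conditions in $Q_{R_0}(x_0)$:
\begin{itemize}
\item[(i)] $u_\nu\in L^q_tL^{p,\infty}_x$ with $\frac3p+\frac2q=1$ and $3<p<\infty$;
\item[(ii)] $\norm{u_\nu}_{L^\infty_tL^{3,\infty}_x}\le\ep(\Om,3,3)$;
\item[(iii)] $\pa_\nu u_\nu\in L^q_tL^p_x$ with $\frac3p+\frac2q=2$ and $\frac32<p<3$.
\end{itemize}
\end{coro}

\begin{rem}
For a flat wall, $u_\nu=u_3$ and $\pa_\nu u_\nu=\pa_3u_3$. The interior theorems quoted above do not give the analogues of {\rm(i)}--{\rm(iii)}, and the one-entry criteria of Cao and Titi \cite{CT} are not scale invariant. The no-slip condition is an essential help in our proof. The conclusion cannot be improved to a bound for $\na u$, because the shear flow of \cite{SS10} has $u_\nu\equiv0$.
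\end{rem}

Our second purpose is to drop the smallness. Bounded scaled energy, the so-called type I bound, is the starting point of most blow-up arguments. At a flat wall Barker and Prange \cite{BP} derived it from the bound $|u|\le C/\sqrt{-t}$ on the whole velocity. We derive it from the normal component alone, and for an entire boundary layer instead of a single half-ball.

\begin{theo}\label{thmB}
Let $(p,q)$ be strictly admissible, and let $(u,\pi)$ be a suitable weak solution of \eqref{nse}--\eqref{noslip} with $\calN<\infty$. There is $C_*=C_*(\Om,p,q,\calN)$ such that, for every $R_1<R_0$,
\begin{equation}\label{typeI}
\limsup_{r\to0}\frac1r\Big(\esssup_{-r^2<t<0}\int_{\Om_r\cap B_{R_1}(x_0)}|u|^2\,dx+\int_{-r^2}^0\int_{\Om_r\cap B_{R_1}(x_0)}|\na u|^2\,dx\,dt\Big)\le C_* .
\end{equation}
Moreover, at most $C_*$ points $(x,0)$ with $x\in\pa\Om\cap B_{R_0}(x_0)$ are singular.
\end{theo}

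Theorem \ref{thmB} applies whenever $u_\nu\in L^\infty_tL^{3,\infty}_x$, for example if $|u_\nu|\le C/|x-x_0|$ with any constant $C$.

Lastly we turn to the pressure. Seregin and \v Sver\'ak \cite{SS02} proved that a solution in $\R^3$ stays smooth as long as its pressure is bounded below. At a no-slip wall the identity behind their proof acquires a term containing the wall shear, which has no sign. The two theorems above allow us to avoid this term.

\begin{theo}\label{thmC}
Let $(u,\pi)$ be a smooth solution of the Navier-Stokes equations in $\overline\Om\times[-1,0)$ with $u=0$ on $\pa\Om$ and $\int_\Om\pi\,dx=0$. Suppose that $\pi\ge-M$ for some constant $M$. Then \eqref{typeI} holds near every boundary point, and only finitely many points of $\pa\Om\times\{0\}$ are singular. At each singular point $(x_0,0)$ with $x_0\in\pa\Om$,
\begin{equation}\label{atom}
\lim_{\rho\to0}\ \limsup_{t\to0}\int_{\pa\Om\cap B_\rho(x_0)}\pi(x,t)\,dS\ \ge\ \ep(\Om,2,4)^2 .
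\end{equation}
In particular, there is no boundary singularity if the traces $\pi(\cdot,t)|_{\pa\Om}$ are uniformly integrable.
\end{theo}

\begin{rem}
Three questions are left open. We do not treat $p=\infty$, we do not know whether $\calN<\infty$ alone implies regularity, and we do not exclude the concentration \eqref{atom}. Our results make no claim about interior points.
\end{rem}

Let us describe the method. As in Chae and Wolf \cite{CW}, we test the local energy inequality with a backward caloric function of one space variable, so that every cubic term contains $u_\nu$. In the interior that function is the heat kernel, which is neutral for the scaling, and the errors from all scales add up. At a no-slip wall we may use its derivative, which is positive on the side of the fluid. This gains a full power of the ratio of scales. To keep the gain we estimate the pressure in thin layers by a quantity which is linear in the scaled energies, with decaying weights on larger scales. For Theorem \ref{thmB} we show in addition that a large, nearly tangential flow near the wall must be thinly spread along it. This uses a pressure-free identity with a convex weight, related to the identity in \cite{SS02}.

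Section \ref{prelim} collects known results and localizes the problem. Section \ref{stokes} contains the pressure estimate. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} are proved in Sections \ref{proofA}, \ref{proofB} and \ref{proofC}.

\section{Preliminaries}\label{prelim}

Constants $c$ depend only on $\Om$ and on exponents. Constants $C$ may also depend on the solution. The outer unit normal is $n=-\nu$, and $S_r=\Om_r\times(-r^2,0)$. We fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,\frac12]$ and $\chi=0$ on $[1,\infty)$.

We choose $r_0\le\frac12$ so small that $d$ is smooth on $\overline{\Om_{r_0}}$ and $\pa\Om$ is a nearly flat graph in each ball of radius $2r_0$ centered on it. Let $r\le r_0$ and $1\le s\le s_1<\infty$ with $\frac1s-\frac1{s_1}\le\frac13$. Then
\begin{gather}
\norm{h}_{L^s(\Om_r)}\le cr\norm{\pa_\nu h}_{L^s(\Om_r)}\qquad\mbox{if }h|_{\pa\Om}=0,\label{poinc}\\
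r^{\frac1s}\norm{h}_{L^s(\pa\Om)}+r^{\frac3s-\frac3{s_1}}\norm{h}_{L^{s_1}(\Om_r)}\le c\big(\norm{h}_{L^s(\Om_r)}+r\norm{\na h}_{L^s(\Om_r)}\big).\label{sob}
\end{gather}
The first follows by integration along normals. For the second, cover $\Om_r$ with bounded overlap by uniformly Lipschitz cells of size $r$, and sum the trace and Sobolev inequalities.

\begin{defin}
A pair $(u,\pi)$ is a suitable weak solution of \eqref{nse}--\eqref{noslip} if $u\in L^\infty_tL^2_x$, $\na u\in L^2$ and $\pi\in L^{3/2}$ in $Q_{R_0}(x_0)$, the equations hold in the sense of distributions and traces, and for almost every $t$
\begin{equation}\label{lei}
\int|u|^2\Phi(t)\,dx+2\int^t\!\!\int|\na u|^2\Phi\le\int^t\!\!\int\Big(|u|^2(\Phi_t+\De\Phi)+(|u|^2+2\pi)\,u\cdot\na\Phi\Big).
\end{equation}
Here $\Phi\ge0$ is any smooth function vanishing near $|x-x_0|=R_0$ and near $t=-R_0^2$. No condition is imposed on $\Phi$ along $\pa\Om$.
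\end{defin}

The following facts are from \cite{CKN,Ser02,SSS,VS}; see also \cite[Section 2]{AB}.

\begin{prop}\label{known}
Let $(u,\pi)$ be a suitable weak solution.
\begin{itemize}
\item[(1)] We have $u_t,\na^2u,\na\pi\in L^{3/2}_tL^{9/8}_x(Q_R(x_0))$ for $R<R_0$.
\item[(2)] There is $\ep_0>0$ such that, if $x\in\pa\Om\cap B_{R_0}(x_0)$ and $(x,0)$ is singular, then for all small $r$
\[
r^{-2}\int_{Q_r(x)}\big(|u|^3+|\pi-(\pi)_{\Om\cap B_r(x)}|^{3/2}\big)\ge\ep_0,
\]
where $(\pi)_{\Om\cap B_r(x)}$ is the spatial mean.
\item[(3)] The set of $x\in\overline\Om\cap B_{R_0}(x_0)$ for which $(x,0)$ is singular is relatively closed and has zero one dimensional Hausdorff measure.
\item[(4)] If $(x,0)$ is regular, then in some $Q_r(x)$ the functions $u,\na u,\na^2u,u_t,\pi,\na\pi$ belong to $L^{3/2}_tL^m_x$ for every $m<\infty$.
\end{itemize}
\end{prop}

By (3), almost every sphere about $x_0$ misses the singular set at time $0$. By compactness, for each $R_1<R_0$ there are $R_1<\rho_1<\rho_2<R_0$ and $t_1\in(-R_0^2,0)$ such that $u$ is bounded and has the integrability in (4) on
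\begin{equation}\label{shell}
\calA\times(t_1,0),\qquad \calA=\Om\cap\{\rho_1<|x-x_0|<\rho_2\}.
\end{equation}
We call $\calA$ a \emph{regular shell}.

Let $A$ be the Stokes operator in $\Om$ and $\mathbb P$ the Helmholtz projection.

\begin{prop}[\cite{Giga,GS}]\label{maxreg}
Let $1<a,s<\infty$ and $h\in L^a(-1,0;L^s(\Om))$. The problem
\begin{equation}\label{stokeseq}
U_t-\De U+\na P=h,\quad \dv U=0,\quad U|_{\pa\Om}=0,\quad U|_{t=-1}=0,\quad\int_\Om P\,dx=0
\end{equation}
has a unique solution with
\[
\norm{U_t}_{L^a_tL^s_x}+\norm{U}_{L^a_tW^{2,s}_x}+\norm{\na P}_{L^a_tL^s_x}\le c\norm{h}_{L^a_tL^s_x}.
\]
It is given by Duhamel's formula. For $s\le s_1<\infty$, $k\le2$ and $0<t\le1$, the operator $\na^ke^{-tA}\mathbb P:L^s\to L^{s_1}$ has norm at most $ct^{-\frac k2-\frac32(\frac1s-\frac1{s_1})}$.
\end{prop}

Combining the last bound with the trace inequality \eqref{sob} for $r=r_0\sqrt t$, we get
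\begin{equation}\label{semi}
\norm{\na e^{-tA}\mathbb Ph}_{L^{s_1}(\pa\Om)}\le ct^{-\frac12-\frac1{2s_1}-\frac32(\frac1s-\frac1{s_1})}\norm{h}_{L^s(\Om)} .
\end{equation}
For a tensor $F$, we denote by $(U[F],P[F])$ the solution of \eqref{stokeseq} with $h=-\dv F$.

We now cut the solution off in a regular shell, a device taken from \cite{NP,AB}.

\begin{lemm}\label{trunc}
Let $R_1<R_0$. There are $t_1<0$, a solenoidal field $v\in L^\infty_tL^2_x\cap L^2_tH^1_0$ on $\Om\times(-\infty,0)$ which vanishes for $t<t_1$, and $f\in L^{3/2}_tL^2_x$, with the following properties. Put $P=P[v\otimes v]$.
\begin{itemize}
\item[(1)] In $\Om\times(t_1,0)$ we have $v_t-\De v+\dv(v\otimes v)+\na P=f$. The pair $(v,P)$ satisfies \eqref{lei}, with $2\int^t\!\int f\cdot v\,\Phi$ added on the right, for all smooth $\Phi\ge0$ on $\overline\Om\times[t_1,0]$ vanishing near $t=t_1$.
\item[(2)] In $(\Om\cap B_{R_1}(x_0))\times(t_1,0)$ we have $v=u$ and $\na(\pi-P)\in L^{3/2}_tL^2_x$.
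\item[(3)] In $\Om_{r_0}\times(t_1,0)$ we have $|v_\nu|\le|u_\nu|\mathbf 1_{B_{R_0}(x_0)}+Cd^{1/2}$.
\end{itemize}
\end{lemm}

\begin{proof}
Take a regular shell \eqref{shell} and let $\calA'$ be its middle third. Let $\varphi$ be a radial cut-off, $0\le\varphi\le1$, which passes from $1$ to $0$ strictly between the radii of $\calA'$. The function $u\cdot\na\varphi$ has zero trace and zero mean on the Lipschitz domain $\calA'$. Bogovski\u\i's operator \cite[Section III.3]{Galdi} gives $w$ with
\[
\dv w=u\cdot\na\varphi,\qquad w\in L^{3/2}_tW^{2,m}_0(\calA'),\qquad w_t\in L^{3/2}_tL^m_x\qquad(m<\infty).
\]
Extend $w$ by zero. The parabolic embedding with large $m$ gives $w\in L^\infty_tC^{1/2}_x$, so $|w|\le Cd^{1/2}$. For $t>t_1$ put $v=\varphi u-w$ and $\Pi=\varphi\pi$. Then (3) holds.

The force $f_0=v_t-\De v+\dv(v\otimes v)+\na\Pi$ is supported in $\overline{\calA'}$ and belongs to $L^{3/2}_tL^2_x$. Inside the inner radius of $\calA'$ we have $(v,\Pi)=(u,\pi)$. For $|x-x_0|>\rho_1$, the field $v$ is bounded and $v_t,\na^2v,\na\Pi\in L^{3/2}$, so the local energy equality holds there. A partition of unity gives the local energy inequality for $(v,\Pi)$ with force $f_0$.

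After increasing $t_1$, we may assume $v(t_1)\in H^1_0$. The Stokes problem with this initial value and force $f_0$ has a pressure $H$ with $\na H\in L^{3/2}_tL^2_x$. By uniqueness, $\na\Pi=\na P+\na H$. Since $\int Hv\cdot\na\Phi=-\int\Phi v\cdot\na H$, assertions (1) and (2) hold with $f=f_0-\na H$.
\end{proof}

Until the end of Section \ref{proofB}, $v$, $P$ and $f$ are as in Lemma \ref{trunc}. We fix $\ga=\frac1{2p}<\frac13$, where $p$ is the exponent in \eqref{defN}, and define
\begin{gather*}
e(r)=\frac1r\Big(\esssup_{-r^2<t<0}\int_{\Om_r}|v|^2\,dx+\int_{S_r}|\na v|^2\Big),\qquad
\calE(r)=\sup_{\rho\ge r}\Big(\frac r\rho\Big)^{\ga}e(\rho),\\
N(r)=r^{1-\frac3p-\frac2q}\norm{v_\nu}_{L^q(-r^2,0;X^p(\Om_r))}.
\end{gather*}
The term $Cd^{1/2}$ in (3) contributes $O(r^{\frac32-\frac2p})$ to $N(r)$. Therefore
\begin{equation}\label{basic}
\limsup_{r\to0}N(r)\le c\calN,\qquad \calE(r)\le\frac Cr,\qquad e(\Lambda r)\le\calE(\Lambda r)\le\Lambda^\ga\calE(r)\quad(\Lambda\ge1).
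\end{equation}

\section{Stokes equations and the pressure in a boundary layer}\label{stokes}

We first bound the pressure at a fixed time by the stress and the wall shear.

\begin{lemm}\label{fixedtime}
Let $F\in L^a_tW^{1,\si}_0(\Om)$ with $1<a,\si<\infty$, and let $1<s<\infty$ and $r\le r_0$. At almost every time,
\begin{equation}\label{dual}
\norm{P[F]}_{L^s(\Om_r)}\le c\norm{F}_{L^s(\Om)}+cr^{\frac1s}\norm{\na U[F]}_{L^s(\pa\Om)} .
\end{equation}
If at that time $F=0$ in $\Om_\rho$, where $\rho\ge2r$, then the first term on the right can be replaced by $cr^{\frac1s}\rho^{-3+\frac2s}\norm{F}_{L^1(\Om)}$.
\end{lemm}

\begin{proof}
Let $g\in C_c^\infty(\Om_r)$ with $\norm g_{L^{s'}}=1$. Its mean $\bar g$ over $\Om$ satisfies $|\bar g|\le cr^{1/s}$. Solve $\De\psi=g-\bar g$ with $\pa_n\psi=0$, and multiply \eqref{stokeseq} by $\na\psi$. The field $U=U[F]$ is orthogonal to gradients, so $\int U_t\cdot\na\psi=0$ and $\int\na U:\na^2\psi=-\int U\cdot\na\De\psi=0$. Hence
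\begin{equation}\label{dualid}
\int_\Om P[F]\,g\,dx=-\int_\Om F:\na^2\psi\,dx-\int_{\pa\Om}\pa_nU\cdot\na\psi\,dS .
\end{equation}
Elliptic regularity gives $\norm{\na^2\psi}_{L^{s'}}\le c$. The second derivatives of the Neumann function are bounded by $c|x-y|^{-3}$, see \cite{Sol}. Thus for $d(x)\ge\rho\ge2r$,
\[
|\na^2\psi(x)|\le c\Big(\int_{\Om_r}|x-y|^{-3s}dy\Big)^{\frac1s}\le cr^{\frac1s}\rho^{-3+\frac2s}.
\]

It remains to prove $\norm{\na\psi}_{L^{s'}(\pa\Om)}\le cr^{1/s}$. Let $\psi_1$ solve $\De\psi_1=g-\bar g$ with $\psi_1|_{\pa\Om}=0$. Then $\pa_n\psi_1(y)=\int_\Om\mathcal K(x,y)(g(x)-\bar g)\,dx$, where the Poisson kernel satisfies $0\le\mathcal K(x,y)\le c\,d(x)|x-y|^{-3}$. Since
\[
\int_{\pa\Om}\mathcal K\,dS_y=1,\qquad\int_{\Om_r}\mathcal K\,dx\le cr,\qquad\int_\Om\mathcal K\,dx\le c,
\]
H\"older's inequality gives $\norm{\pa_n\psi_1}_{L^{s'}(\pa\Om)}\le cr^{1/s}$. On $\pa\Om$, the vector $\na\psi$ is the tangential gradient of the harmonic function $\psi-\psi_1$, whose normal derivative is $-\pa_n\psi_1$. By the $L^{s'}$ estimate for the Neumann problem \cite{FJR}, the tangential gradient of a harmonic function is bounded in $L^{s'}(\pa\Om)$ by its normal derivative. This completes the proof.
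\end{proof}

To an admissible pair $(p,q)$ we attach the dual exponents $a=q'\in(1,2)$ and $b=p'\in(1,3)$. By \eqref{adm} we can choose $\si\in(1,\frac32)$ with
\[
\frac1b\le\frac1\si\le\frac1b+\frac13,\qquad\frac2a+\frac3\si\ge4 .
\]
If $(p,q)$ is strictly admissible, we choose it so that the last inequality is strict. Define $l\in(2,\infty)$ and $m\in(2,6)$ by $\frac1l=\frac1a-\frac12$ and $\frac1m=\frac1\si-\frac12$. Then $\frac2l+\frac3m\ge\frac32$, with strict inequality in the strict case. We use the scale invariant norms
\[
[h]_r=r^{2-\frac2a-\frac3b}\norm h_{L^a_tL^b_x(S_r)},\qquad K(r)=r^{1-\frac2l-\frac3m}\norm v_{L^l_tL^m_x(S_r)} .
\]
Interpolation between $L^\infty_tL^2_x$ and $L^2_tL^6_x$ gives
\begin{equation}\label{Ke}
K(r)^2\le c\,e(r).
\end{equation}

\begin{prop}\label{pressure}
Let $(p,q)$ be any admissible pair with $1/p\ge\ga$. For $16r\le R\le r_0$,
\begin{equation}\label{presest}
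\big[\,|v|^2+|P|\,\big]_r\le c\Big(\frac Rr\Big)^3K(R)\,e(R)^{\frac12}+c\Big(\frac rR\Big)^{2\ga}\calE(R).
\end{equation}
\end{prop}

\begin{proof}
Put $\chi_\rho(x,t)=\chi(d(x)/\rho)\mathbf 1_{\{t>-\rho^2\}}$, and let $j_0$ be the largest integer with $2^{j_0}R\le r_0$. We split $v\otimes v=\sum_{j=0}^{j_0+1}F_j$, where
\[
F_0=\chi_R\,v\otimes v,\qquad F_j=(\chi_{2^jR}-\chi_{2^{j-1}R})\,v\otimes v\quad(1\le j\le j_0),
\]
and $F_{j_0+1}=(1-\chi_{2^{j_0}R})\,v\otimes v$.

\emph{Step 1: the near part.} Let $Y=R^{\frac2a+\frac3\si-3}K(R)e(R)^{1/2}$. By H\"older's inequality,
\begin{equation}\label{Y}
\big\|\,|v||\na v|+R^{-1}|v|^2\,\big\|_{L^a_tL^\si_x(S_R)}\le cY .
\end{equation}
Thus $\na F_0$ and $R^{-1}F_0$ are bounded by $cY$ in $L^a_tL^\si_x$. By Proposition \ref{maxreg}, so are $\pa_tU[F_0]$, $\na^2U[F_0]$ and $\na P[F_0]$. Since $U[F_0]=0$ for $t<-R^2$, the same is true of $R^{-2}U[F_0]$ and, by interpolation, of $R^{-1}\na U[F_0]$. Now \eqref{dual} with $s=\si$ and the trace inequality give $\norm{P[F_0]}_{L^a_tL^\si_x(S_R)}\le cRY$. We apply the Sobolev inequality \eqref{sob} to $P[F_0]$ and to $|v|^2$, and obtain
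\[
\big[\,|v|^2+|P[F_0]|\,\big]_R\le cR^{2-\frac2a-\frac3b}R^{1+\frac3b-\frac3\si}Y=cK(R)e(R)^{\frac12}.
\]
Since $[h]_r\le(R/r)^3[h]_R$, this gives the first term of \eqref{presest}.

\emph{Step 2: wall shear of a far part.} Let $1\le j\le j_0$ and $\rho=2^jR$. We claim that
\begin{equation}\label{shear}
\norm{\na U[F_j](t)}_{L^b(\pa\Om)}\le c\rho^{-2+\frac2b}e(\rho),\qquad -r^2<t<0 .
\end{equation}
Write $F_j=G'+G''$, where $G'=F_j\mathbf 1_{\{t\le-\rho^2/4\}}$.

By \eqref{Y} and \eqref{Ke} at scale $\rho$, we have $\norm{\dv G'}_{L^1_tL^\si_x}\le c\rho^{-1+3/\si}e(\rho)$. The time elapsed in Duhamel's formula for $U[G'](t)$ is at least $\rho^2/8$. Hence \eqref{semi} gives
\[
\norm{\na U[G'](t)}_{L^b(\pa\Om)}\le c\rho^{-1-\frac1b-\frac3\si+\frac3b}\rho^{-1+\frac3\si}e(\rho)=c\rho^{-2+\frac2b}e(\rho).
\]

The tensor $G''$ vanishes in $\Om_{\rho/4}$, and $\norm{G''(t)}_{L^1}\le c\rho\,e(\rho)$ for almost every $t$. Extend it by zero to $\R^3$, and solve
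\[
(\pa_t-\De)\Psi=-\curl(-\De)^{-1}\dv G''\quad\mbox{in }\R^3,\qquad\Psi=0\quad\mbox{for }t\le-\rho^2/4 .
\]
Then $(\pa_t-\De)\curl\Psi$ equals $-\dv G''$ up to a gradient. The kernel of $\na^{k+2}(-\De)^{-1}e^{s\De}$ is bounded by $c|x|^{-3-k}$, uniformly in $s\ge0$. The layer $\Om_{\rho/8}$ is at distance at least $\rho/8$ from the support of $G''$, and $b>1$. So Minkowski's inequality yields, for $k\le2$,
\begin{equation}\label{Psi}
\rho^{-2}\norm{\na^k\Psi(t)}_{L^b(\Om_{\rho/8})}+\norm{\na^k(\pa_t-\De)\Psi(t)}_{L^b(\Om_{\rho/8})}\le c\rho^{-2-k+\frac3b}e(\rho).
\end{equation}
Let $\zeta=\chi(8d/\rho)$. The field $U[G'']-\curl((1-\zeta)\Psi)$ is solenoidal and coincides with $U[G'']$ near $\pa\Om$. It solves \eqref{stokeseq}, with a modified pressure, for the force $h=(\pa_t-\De)\curl(\zeta\Psi)$. This force vanishes for $t\le-\rho^2/4$, and $\norm{h(t)}_{L^b(\Om)}\le c\rho^{-3+3/b}e(\rho)$ by \eqref{Psi}. Therefore \eqref{semi} gives
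\[
\norm{\na U[G''](t)}_{L^b(\pa\Om)}\le c\rho^{-3+\frac3b}e(\rho)\int_0^{\rho^2}s^{-\frac12-\frac1{2b}}ds\le c\rho^{-2+\frac2b}e(\rho).
\]
This proves \eqref{shear}.

\emph{Step 3: summation.} For $t>-r^2$ we have $F_j=G''$. The second assertion of Lemma \ref{fixedtime} and \eqref{shear} give $\norm{P[F_j](t)}_{L^b(\Om_r)}\le cr^{1/b}\rho^{-2+2/b}e(\rho)$. Since $2-\frac2b=\frac2p\ge2\ga$,
\[
\big[P[F_j]\big]_r\le c\Big(\frac r\rho\Big)^{\frac2p}e(\rho)\le c\Big(\frac rR\Big)^{2\ga}2^{-\ga j}\calE(R).
\]
For $j=j_0+1$ we have $r_0<\rho\le2r_0$. The same argument then applies with $\Om\times(-1,0)$ in place of $S_\rho$ and the total energy of $v$ in place of $e(\rho)$. The total energy is at most $c\,e(1+\operatorname{diam}\Om)\le c2^{\ga j}\calE(R)$, so the final bound is unchanged. Summing over $j$ proves \eqref{presest}.
\end{proof}

We apply this to the scaled energy flux in the normal direction,
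\[
J(\rho)=\rho^{-2}\int_{S_\rho}(|v|^2+|P|)\,|v_\nu| .
\]
If $X^p=L^p$, H\"older's inequality gives $J(\rho)\le N(\rho)[\,|v|^2+|P|\,]_\rho$. If $X^p=L^{p,\infty}$, choose strictly admissible pairs $(p_1,q)$ and $(p_2,q)$ with $p_1<p<p_2\le2p$ and $\frac1{p_1}+\frac1{p_2}=\frac2p$, and use
\[
\int|gh|\le c\norm g_{L^{p,\infty}}\norm h_{L^{p',1}}\le c\norm g_{L^{p,\infty}}\norm h^{1/2}_{L^{p_1'}}\norm h^{1/2}_{L^{p_2'}} .
\]
In this case $K$ will denote the sum of the quantities attached to the two pairs. In both cases, Proposition \ref{pressure} and \eqref{basic} give, for $\Lambda\ge16$ and $\Lambda\rho\le r_0$,
\begin{equation}\label{flux}
J(\rho)\le cN(\rho)\Big(\Lambda^4K(\Lambda\rho)\,\calE(\rho)^{\frac12}+\Lambda^{-\ga}\calE(\rho)\Big).
\end{equation}

\section{Proof of Theorem \ref{thmA}}\label{proofA}

The next lemma contains the gain due to the wall.

\begin{lemm}\label{decay}
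There are $\te\in(0,\frac14]$ and $c_1$, depending only on $\Om$ and $p$, such that for all small $\rho$
\begin{equation}\label{rec}
\calE(\te\rho)\le\frac14\calE(\rho)+c_1J(\rho)+C\rho^{\frac16}.
\end{equation}
\end{lemm}

\begin{proof}
Let $0<s\le\frac14$ and $r=s\rho$. For $z\ge0$ and $t\le0$ put
\[
\Theta(z,t)=\frac{r\,(z+r)}{(r^2-t)^{3/2}}\exp\Big(-\frac{(z+r)^2}{4(r^2-t)}\Big).
\]
This is a multiple of the derivative of a shifted backward heat kernel. It is positive and satisfies $\Theta_t+\Theta_{zz}=0$. Moreover, $\Theta\ge c^{-1}r^{-1}$ on $[0,r]\times[-r^2,0]$, and
\[
|\pa_z^k\Theta|\le cr\,(r+z+\sqrt{-t})^{-2-k},\qquad k=0,1 .
\]
In the local energy inequality for $v$ we take
\[
\Phi=\Theta(d(x),t)\,\chi(d(x)/\rho)\,\chi(-t/\rho^2).
\]
Its normal derivative on $\pa\Om$ does not vanish, which the no-slip condition permits. The gradient $\na\Phi$ is parallel to $\nu$, and $\Phi\ge c^{-1}r^{-1}$ on $S_r$. Also
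\[
\Phi\le cr^{-1},\qquad|\na\Phi|\le cr^{-2},\qquad|\Phi_t+\De\Phi|\le cr\rho^{-4}+cr^{-2}.
\]
In the last bound, the first term comes from the cut-offs and the second from $\De d$. Since
\[
\int_{S_\rho}|v|^2\le\rho^3e(\rho),\qquad\int_{S_\rho}|f||v|\le C\rho^{\frac23}\big(\rho\,e(\rho)\big)^{\frac12},
\]
we obtain
\begin{equation}\label{erec}
e(s\rho)\le cs\,e(\rho)+cs^{-2}\Big(J(\rho)+C\rho^{\frac16}(1+e(\rho))\Big).
\end{equation}

By definition, $\calE(\te\rho)$ is the larger of $\te^\ga\calE(\rho)$ and $\sup_{\te\le s\le1}(\te/s)^\ga e(s\rho)$. We use \eqref{erec} for $s\le\frac14$, and $e(s\rho)\le4e(\rho)$ for $s\ge\frac14$. Since $\ga<1$, this gives
\[
\calE(\te\rho)\le c\te^\ga\calE(\rho)+c\te^{-2}\Big(J(\rho)+C\rho^{\frac16}(1+\calE(\rho))\Big).
\]
Fix $\te$ with $c\te^\ga\le\frac18$. Then \eqref{rec} follows for small $\rho$.
\end{proof}

\begin{lemm}\label{count}
The number of singular points $(x,0)$ with $x\in\pa\Om\cap B_{R_1}(x_0)$ is at most $c\limsup_{r\to0}\calE(r)^{3/2}$.
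\end{lemm}

\begin{proof}
Let $x_1,\dots,x_k$ be distinct such points, and let $r$ be so small that the balls $B_r(x_i)$ are disjoint and lie in $B_{R_1}(x_0)$. By Lemma \ref{trunc}(2) and Poincar\'e's inequality, $H=\pi-P$ satisfies
\[
r^{-2}\int_{Q_r(x_i)}|H-(H)_{\Om\cap B_r(x_i)}|^{\frac32}\le Cr^{\frac14}.
\]
We sum Proposition \ref{known}(2) over $i$. Proposition \ref{pressure} for the pair $(3,3)$ and $R=16r$, together with \eqref{Ke} and \eqref{basic}, then gives
\[
k\ep_0\le cr^{-2}\int_{S_r}(|v|^2+|P|)^{\frac32}+Ckr^{\frac14}\le c\,\calE(r)^{\frac32}+Ckr^{\frac14}.
\]
It remains to let $r\to0$.
\end{proof}

We now prove Theorem \ref{thmA}. By \eqref{flux} with $\Lambda=16$, \eqref{Ke} and \eqref{basic}, we have $J(\rho)\le cN(\rho)\calE(\rho)$. If $\calN\le\ep$ and $\ep=\ep(\Om,p,q)$ is small enough, then \eqref{rec} gives
\[
\calE(\te\rho)\le\tfrac12\calE(\rho)+C\rho^{\frac16}
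\]
for all small $\rho$. Since $\calE$ is locally bounded, iteration yields $\calE(\rho)\to0$. By Lemma \ref{count} there is no singular point on $\pa\Om\cap B_{R_1}(x_0)$ at time $0$. As $R_1<R_0$ is arbitrary, the theorem follows.
\qed

\begin{proof}[Proof of Corollary \ref{corA}]
In case (i), the pair $(p,q)$ is strictly admissible and the power of $r$ in \eqref{defN} is zero. Thus $\calN=0$ by absolute continuity of the time integral. In case (ii) we use the pair $(3,3)$, for which $\calN\le\norm{u_\nu}_{L^\infty_tL^{3,\infty}_x}$. In case (iii), $(p,q)$ is admissible. Integration along normals bounds the expression in \eqref{defN}, on any smaller ball, by $c\norm{\pa_\nu u_\nu}_{L^q(-r^2,0;L^p)}$. This tends to zero.
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{proofB}

When $\calN$ is large, the smallness in \eqref{flux} has to come from $K$. The following proposition improves \eqref{Ke} for large energies.

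\begin{prop}\label{spread}
Let $(p,q)$ be strictly admissible and $\calN<\infty$. For every $\eta>0$ there is $L=L(\Om,p,q,\calN,\eta)$ such that
\[
K(R)^2\le\eta\,\calE(R)+L\qquad\mbox{for all sufficiently small }R .
\]
\end{prop}

\begin{proof}
Write $E=\calE(R)$. By \eqref{Ke} we may assume $E\ge1$. Let $0<\de<\frac1{10}$. Constants $c_\de$ depend on $\de$, $\Om$, the exponents and $\calN$. The radius $R$ is taken small depending on $\de$ and on the solution.

We rescale by $v\mapsto Rv(Rx,R^2t)$ and keep the notation. Thus $\Om_s$ is now the layer of thickness $s$ in a domain whose boundary has curvature $O(R)$. Time runs over $(-1,0)$. Put
\[
D(t)=\int_{\Om_5}|\na v|^2dx,\qquad\kappa(t)=\norm{v_\nu(t)}_{X^p(\Om_5)},\qquad\mu(t)=\sup_{y\in\pa\Om}\int_{\Om\cap B_2(y)}|v|^2dx .
\]
By \eqref{basic} and Proposition \ref{pressure}, for small $R$,
\begin{equation}\label{data}
\esssup_t\int_{\Om_5}|v|^2+\int_{-1}^0D\,dt+\norm P_{L^a_tL^b_x(\Om_5)}\le cE,\qquad\norm\kappa_{L^q}\le c(1+\calN).
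\end{equation}
We may also assume $R\sqrt E\le1$ and $\norm f_{L^1_tL^2_x}\le1$, since these quantities are $O(R^{1/2})$ and $O(R^{1/6})$. The main point is the estimate
\begin{equation}\label{mu}
\int_{-1}^0\mu\,dt\le c\de E+c_\de E^{\frac34}.
\end{equation}

\emph{Step 1: an inequality without pressure.} For $y\in\pa\Om$ take Cartesian coordinates $(x',x_3)$ with origin $y$ and $e_3=\nu(y)$, and write $v=(v',v_3)$. For small $R$, on the part of $\Om$ where $|x'|\le1/\de$ and $|x_3|\le5$,
\[
|d-x_3|\le\de/2,\qquad|v_3|\le|v_\nu|+c_\de R|v| .
\]
Let $Z_y=\{|x'|<2,\ 3\de<x_3<2\}$ and $\mu_y(t)=\int_{Z_y}|v|^2dx$. By \eqref{poinc},
\begin{equation}\label{thin}
\int_{\Om_{4\de}}|v|^2\le c\de^2D,\qquad\mbox{and hence}\qquad\mu\le\sup_y\mu_y+c\de^2D .
\end{equation}

Choose $k\in C_c^\infty(\de,4)$ with $k'=1$ on $[3\de,2]$, $0\le k'\le1$ on $[2,4]$, and $|k'|\le c/\de$ on $[\de,3\de]$. Put $g(x')=(1+|x'|^2)^{1/2}\chi(\de|x'|)$. Then $|\na'^2g|\le c$ and $\na'^2g\ge-c\de I$ everywhere, while $\na'^2g\ge c_0I$ for $|x'|\le2$, with an absolute $c_0>0$. The field
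\[
V_y=\big(k'(x_3)\na'g,\ -k(x_3)\De'g\big)=\na(k'g)-(k''g+k\De'g)\,e_3
\]
is solenoidal and compactly supported in $\Om_5$. Let $I_y(t)=\int v\cdot V_y\,dx$. The gradient part of $V_y$ does not contribute, so $I_y$ involves only $v_3$. Thus, for almost every $t$,
\begin{equation}\label{I}
|I_y(t)|\le c_\de(\kappa(t)+1).
\end{equation}
By the equation, $I_y$ is absolutely continuous and
\[
I_y'=\int\big(v\otimes v:\na V_y+v\cdot\De V_y+f\cdot V_y\big)\,dx .
\]
The part of $v\otimes v:\na V_y$ which does not contain $v_3$ is $k'\,\na'^2g(v',v')$. We estimate it separately on $Z_y$, on the rest of $\{x_3>3\de\}$, and on $\{\de<x_3<3\de\}$, where \eqref{thin} applies. This gives
\[
\int k'\,\na'^2g(v',v')\,dx\ge c_0\int_{Z_y}|v'|^2dx-c\de E-c\de D .
\]
Since $p>\frac32$ and $\norm v_{L^6(\Om_5)}\le c\sqrt D$, the terms containing $v_3$, including $\int_{Z_y}v_3^2$, are bounded by
\[
c_\de\int_{Z_y\cup\operatorname{supp}V_y}|v_3||v|\,dx\le c_\de\kappa\sqrt D+c_\de RE .
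\]
We take $R$ so small that $c_\de R\le\de$. In view of \eqref{data} and $q>2$, we have found a function $h\ge0$, independent of $y$, such that
\begin{equation}\label{virial}
c_0\,\mu_y(t)\le I_y'(t)+h(t),\qquad\int_{-1}^0h\,dt\le c\de E+c_\de\sqrt E .
\end{equation}

\emph{Step 2: freezing the center.} The best $y$ in \eqref{thin} depends on $t$. We show that it need not be changed too often. Let $v_\de$ be the spatial mollification of $v$ with radius $\de$, and let $Z=\{2\de<d<3\}$, which contains every $Z_y$. We have $\norm{v-v_\de}_{L^2(Z)}^2\le c\de^2D$. By the equation and \eqref{data},
\[
\int_{-1}^0\norm{\pa_tv_\de}_{L^\infty(Z)}dt\le c_\de E .
\]
So we can divide $(-1,0)$ into at most $c_\de\sqrt E$ intervals $T_i$, over each of which this integral is at most $\de\sqrt E$. Fix $t_i\in T_i$, and choose $y_i$ for which $\norm{v_\de(t_i)}_{L^2(Z_{y_i})}$ is at least half of its supremum over $y$. By the triangle inequality and \eqref{thin},
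\begin{equation}\label{freeze}
\mu(t)\le c\mu_{y_i}(t)+c\de^2(E+D(t))\qquad\mbox{for a.e. }t\in T_i .
\end{equation}

Let $G=\{t:\kappa(t)\le E^{1/4}\}$. Its complement in $(-1,0)$ has measure at most $c_\de E^{-1/4}$, so it contributes at most $c_\de E^{3/4}$ to $\int\mu\,dt$. If $T_i\cap G$ has positive measure, let $\alpha_i$ and $\beta_i$ be its essential infimum and supremum. By \eqref{I} and continuity, $|I_{y_i}|\le c_\de E^{1/4}$ at $\alpha_i$ and at $\beta_i$. Integrating \eqref{virial} over these intervals and using \eqref{freeze}, we get
\[
\int_G\mu\,dt\le c\sum_i\big(I_{y_i}(\beta_i)-I_{y_i}(\alpha_i)\big)+c\int_{-1}^0h\,dt+c\de^2E\le c_\de E^{\frac12}E^{\frac14}+c\de E .
\]
This proves \eqref{mu}.

\emph{Step 3: interpolation.} Cover $\Om_1$ with bounded overlap by uniformly Lipschitz cells, each contained in some $B_2(y)$ with $y\in\pa\Om$. On each cell, $\int|v|^{8/3}\le c\norm v_{L^2}^{5/3}\norm v_{H^1}$. Summation gives
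\[
\int_{\Om_1}|v|^{\frac83}dx\le c\mu^{\frac13}\norm v_{L^2(\Om_1)}\norm v_{H^1(\Om_1)},
\]
and therefore
\[
\norm v_{L^{8/3}(S_1)}^2\le cE^{\frac34}\Big(\int_{-1}^0\mu\,dt\Big)^{\frac14}\le cE\big(\de+c_\de E^{-\frac14}\big)^{\frac14}.
\]
By strict admissibility, the point $(\frac1l,\frac1m)$ lies in the open set
\[
\Big\{(\xi_1,\xi_2):0<\xi_1<1,\ \tfrac16<\xi_2<\tfrac12,\ 2\xi_1+3\xi_2>\tfrac32\Big\}.
\]
At every point of this set the corresponding mixed norm of $v$ on $S_1$ is at most $c\sqrt E$. Moreover, $(\frac1l,\frac1m)$ is a convex combination of $(\frac38,\frac38)$, with positive weight, and a point of this set. By H\"older's inequality there is $\beta>0$, depending only on the exponents, with
\[
K(R)^2\le cE\big(\de+c_\de E^{-\frac14}\big)^\beta .
\]
Choose $\de$ with $c(2\de)^\beta\le\eta$. If $E\ge(c_\de/\de)^4$, then $K(R)^2\le\eta E$. Otherwise \eqref{Ke} gives $K(R)^2\le c(c_\de/\de)^4$.
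\end{proof}

We now prove Theorem \ref{thmB}. By \eqref{basic}, \eqref{flux} and \eqref{rec}, for $\Lambda\ge16$ and small $\rho$,
\[
\calE(\te\rho)\le\frac14\calE(\rho)+c(1+\calN)\Big(\Lambda^4K(\Lambda\rho)\calE(\rho)^{\frac12}+\Lambda^{-\ga}\calE(\rho)\Big)+1 .
\]
Fix $\Lambda$ with $c(1+\calN)\Lambda^{-\ga}\le\frac18$. Proposition \ref{spread} gives $K(\Lambda\rho)^2\le\eta\Lambda^\ga\calE(\rho)+L$. Choosing $\eta$ small and using Young's inequality, we find $L_1=L_1(\Om,p,q,\calN)$ such that
\[
\calE(\te\rho)\le\tfrac12\calE(\rho)+L_1
\]
for all small $\rho$. Hence $\limsup_{\rho\to0}\calE(\rho)\le2L_1$. Since $v=u$ in $\Om\cap B_{R_1}(x_0)$ for $t>t_1$, this proves \eqref{typeI}. The bound on the number of singular points follows from Lemma \ref{count}, because $L_1$ does not depend on $R_1$.
\qed

\section{Proof of Theorem \ref{thmC}}\label{proofC}

By the energy equality and Proposition \ref{maxreg}, $\pi\in L^{3/2}(\Om\times(-1,0))$. So $(u,\pi)$ is a suitable weak solution near every boundary point. Put $\Pi=\pi+M\ge0$. Then $\int_\Om(\Pi+|u|^2)\,dx\le C$ for all $t<0$.

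Multiplying the equation by $\na g$, with $g\in W^{2,\infty}(\Om)$, we obtain as in \eqref{dualid}
\begin{equation}\label{moment}
\int_\Om\big(\Pi\De g+u\otimes u:\na^2g\big)\,dx=\int_{\pa\Om}\big(\Pi\,\pa_ng-\pa_nu\cdot\na g\big)\,dS .
\end{equation}
Since $u$ is solenoidal and vanishes on $\pa\Om$, the vector $\pa_nu$ is tangential. For $r\le r_0$ let $g_r=(r-d)_+^2/(2r)$. Then $\na g_r=n$ on $\pa\Om$, and $\na^2g_r=r^{-1}\nu\otimes\nu+O(1)$ in $\Om_r$. For $g=g_r$ the wall shear drops out of \eqref{moment}, and
\[
\Big|\frac1r\int_{\Om_r}(\Pi+u_\nu^2)\,dx-\int_{\pa\Om}\Pi\,dS\Big|\le c\int_{\Om_r}(\Pi+|u|^2)\,dx\le C .
\]
Using this first with $r=r_0$ and then with general $r$, we get
\begin{equation}\label{layer}
\int_{\pa\Om}\Pi\,dS+\frac1r\int_{\Om_r}(\Pi+u_\nu^2)\,dx\le C,\qquad r\le r_0,\quad t<0 .
\end{equation}
Thus $\calN<\infty$ for the strictly admissible pair $(2,5)$, at every $x_0\in\pa\Om$. We apply Theorem \ref{thmB} to a finite cover of $\pa\Om$. It gives \eqref{typeI} and the finiteness of the boundary singular set. In particular, for small $r$,
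\begin{equation}\label{layer2}
\int_{\Om_r}(\Pi+|u|^2)\,dx\le Cr,\qquad-r^2<t<0 .
\end{equation}

Now let $(x_0,0)$ be singular, with $x_0\in\pa\Om$, and let $0<\rho\le r_0$. Take a regular shell $\calA$ with radii $\rho_1<\rho_2<\rho$. Let $0\le\varphi\le1$ be a cut-off equal to $1$ on $B_{\rho_1}(x_0)$ and supported in $B_{\rho_2}(x_0)$. We use $g=\varphi g_r$ in \eqref{moment}. By \eqref{layer} and \eqref{layer2}, for $-r^2<t<0$,
\begin{equation}\label{local}
\frac1r\int_{\Om_r}\varphi\,u_\nu^2\,dx\le\int_{\pa\Om}\varphi\,\Pi\,dS+Cr+Cr\norm{\na u(t)}_{L^\infty(\calA)} .
\end{equation}
In the shell, $\norm{\na u}_{L^\infty}\le C\norm u_{W^{2,6}}^{2/3}\norm u_{L^\infty}^{1/3}$, which belongs to $L^{9/4}(t_1,0)$. Hence the mean square over $(-r^2,0)$ of the last term in \eqref{local} tends to zero.

Let $\calN$ be the number \eqref{defN} for the pair $(2,4)$ and the ball $B_{\rho_1}(x_0)$. By \eqref{local},
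\[
\calN^2=\limsup_{r\to0}\Big(\frac1{r^2}\int_{-r^2}^0\Big(\frac1r\int_{\Om_r\cap B_{\rho_1}(x_0)}u_\nu^2\,dx\Big)^2dt\Big)^{\frac12}
\le\limsup_{t\to0}\int_{\pa\Om\cap B_\rho(x_0)}(\pi+M)\,dS .
\]
Since $(x_0,0)$ is singular, Theorem \ref{thmA} gives $\calN>\ep(\Om,2,4)$. The right-hand side is monotone in $\rho$, and the contribution of $M$ is $O(\rho^2)$. Letting $\rho\to0$ proves \eqref{atom}. Uniform integrability of the traces contradicts \eqref{atom}, which gives the last assertion.
\qed

\end{document}
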